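\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,geometry,amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\title{\textbf{On the existence of bi-hyperbolic solutions with prescribed limit shapes in the $N$-body problem}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the scattering problem for $N\geq3$ Newtonian bodies in $\R^d$, with $d\geq 2\lfloor N/2\rfloor$. We prove that any two affinely independent configurations of the same norm are, after applying an isometry to one of them, the past and future asymptotic velocities of a collisionless solution, and that there are infinitely many such solutions. This holds for almost all masses. It holds for all masses if $N=3$, if $d\geq 2N-2$, or if $d\geq\max\{N+1,134\}$. In these cases a scattered beam reaches an open, dense, full measure set of limit shapes. The solutions are obtained by joining two action minimizing half entire motions, near total collision, along a parabolic rotation of the regular simplex. We also prove that these minimizers are unique.
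\end{abstract}

\section{Introduction and main results}

This paper concerns entire solutions of the $N$-body problem which are hyperbolic both in the past and in the future. Half entire expansive solutions are by now well understood. Maderna and Venturelli \cite{MV} showed that every initial configuration can be joined to every hyperbolic limit shape. Polimeni and Terracini \cite{PT} obtained hyperbolic, parabolic and hyperbolic-parabolic motions in a single framework, by minimizing a renormalized action. The natural next question is whether one can prescribe the asymptotic behaviour at both ends.

Consider masses $m_1,\dots,m_N>0$ with positions $r_1,\dots,r_N\in\R^d$. The configuration space
\[
\X=\Big\{x=(r_1,\dots,r_N):\ \sum_i m_ir_i=0\Big\}
\]
carries the mass scalar product $\langle\cdot,\cdot\rangle$, with norm $\|\cdot\|$. We write $x_{ij}=r_i-r_j$ and denote by $\Omega\subset\X$ the set of collisionless configurations. With the gradient taken in the mass product, Newton's equations and the energy are
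\begin{equation}\label{newton}
\ddot x=\nabla U(x),\qquad U(x)=\sum_{i<j}\frac{m_im_j}{|x_{ij}|},\qquad h=\tfrac12\|\dot x\|^2-U(x).
\end{equation}

\begin{defn}
A solution is \emph{hyperbolic} if $\dot x(t)$ tends to a limit in $\Omega$ as $t\to+\infty$. A solution $x:\R\to\Omega$ is \emph{bi-hyperbolic} if both limits $\dot x(\pm\infty)$ exist and belong to $\Omega$. The \emph{shape} of a configuration is its class modulo $O(d)$ and dilations. A configuration is \emph{non-flat} if its $N$ points are affinely independent, and a motion is non-flat if it is so at every time.
\end{defn}

Non-flat configurations exist when $d\geq N-1$, and then they form an open dense subset of $\Omega$ of full measure.

Conservation of energy forces $\|\dot x(-\infty)\|=\|\dot x(+\infty)\|$. The scattering problem asks which pairs of asymptotic velocities satisfying this condition actually occur. It was raised in \cite{MV,DMMY}, and the question whether a scattered beam has dense image is the last of Montgomery's four open questions \cite{Mont}. Duignan, Moeckel, Montgomery and Yu \cite{DMMY} proved, by studying weakly interacting orbits, that a generic incoming velocity is related to a set of outgoing velocities with nonempty interior. Moeckel \cite{Moe26} obtained global results for the isosceles three-body problem with regularized binary collisions. Lie and Yu \cite{LY} solved the planar problem for strong force potentials, where collisions have infinite action. For the Newtonian potential the problem is described as open even for three bodies in the plane \cite{MV2}.

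Our main theorem solves the problem at the level of shapes, for any number of bodies, provided the space is large enough for the generic shape.

\begin{thm}\label{main}
Let $N\geq3$ and $d\geq2\lfloor N/2\rfloor$. There is a closed set $\mathcal Z\subset(0,+\infty)^N$ of measure zero such that the following holds for all masses outside $\mathcal Z$. For any non-flat $a,b\in\X$ with $\|a\|=\|b\|$ and any sufficiently small $\varepsilon>0$, there are $R\in O(d)$ and a non-flat solution $x:\R\to\Omega$ of \eqref{newton} with
\[
\lim_{t\to-\infty}\dot x(t)=a,\qquad \lim_{t\to+\infty}\dot x(t)=Rb,\qquad \|x(0)\|=\varepsilon .
\]
One can take $\mathcal Z=\emptyset$ in each of the following cases:
\[
\text{\emph{(i)} } N=3;\qquad \text{\emph{(ii)} } d\geq2N-2;\qquad \text{\emph{(iii)} } d\geq\max\{N+1,134\}.
\]
\end{thm}

Letting $\varepsilon\to0$ gives infinitely many non-congruent solutions. For odd $N$, the dimension $2\lfloor N/2\rfloor=N-1$ is the smallest in which non-flat configurations exist. Case (ii) is the problem with no restriction on the dimension, since every motion of $N$ bodies takes place in a space of dimension at most $2N-2$ \cite{AC}.

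\begin{cor}
Under the assumptions of Theorem \ref{main}, the future limit shapes of the bi-hyperbolic solutions with a given non-flat incoming velocity contain an open dense set of full measure in the space of shapes.
\end{cor}

In other words, the generic outgoing relative speeds $|b_{ij}|$ are tied to the incoming ones only by the energy. Theorem \ref{main} does not settle the scattering problem in its original form, for two reasons. The isometry $R$ is not prescribed, and for $N\geq4$ the dimensions $d=2,3$ are not covered.

Our second theorem describes the half entire motions from which the solutions are built. An \emph{ejection motion} is a hyperbolic solution $x:(0,+\infty)\to\Omega$ with $x(t)\to0$ as $t\to0^+$.

\begin{thm}\label{ejection}
Let $N\geq3$ and $d\geq N-1$, and let the masses be arbitrary. For every non-flat $b\in\X$ there is exactly one non-flat ejection motion with $\dot x(+\infty)=b$. It minimizes the action on every compact interval, and its shape tends to the regular simplex as $t\to0^+$.
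\end{thm}

The strategy is the following. By Theorem \ref{ejection}, the minimizers associated with $a$ and $b$ leave total collision with the same shape. In even dimension the regular simplex can move on a Keplerian parabola. After blowing up total collision, this motion is a heteroclinic orbit from the collapsing simplex to the expanding one. We prove that it is transversal modulo isometries, and then shadow the three pieces by a degree argument. Transversality comes from an inequality that decomposes over the triangular faces of the simplex, which is why it can hold for all masses at once.

The idea of passing near total collision along a parabolic homographic motion is due to Moeckel, who used it for three bodies in the plane at negative energy \cite{Moe89}; see also \cite{MM}. We combine McGehee's blow-up \cite{McG} with the reduction by Gram matrices of Albouy and Chenciner \cite{AC}. Quadratic forms like the one in Section \ref{sec:adm} appear in the stability theory of elliptic Lagrange solutions \cite{HLS}. The convexity of $U$ in the squared distances, on which our uniqueness proof rests, is familiar from the theory of central configurations.

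\section{The setting}

By the scaling symmetries of \eqref{newton} we may assume $\sum m_i=1$, and $h=1$ in Theorem \ref{main}. Put
\[
n=N-1,\qquad q=\tfrac12n(n+1)-1 .
\]
Choose $p_1,\dots,p_N\in\R^n$ with $\sum m_ip_i=0$ and $\sum m_ip_ip_i^T=\Id$. The formula $r_i=X^Tp_i$ identifies $\X$ isometrically with the $n\times d$ matrices $X$, and non-flat means $\operatorname{rank}X=n$. The vectors $e_{ij}=p_i-p_j$ satisfy
\[
\sum_{i<j}m_im_je_{ij}e_{ij}^T=\Id,\qquad |e_{ij}|^2=m_i^{-1}+m_j^{-1},
\]
and the matrices $e_{ij}e_{ij}^T$ form a basis of the symmetric $n\times n$ matrices. The Gram matrix $G=XX^T$ determines $X$ up to $O(d)$, and $|x_{ij}|^2=e_{ij}^TGe_{ij}$. Newton's equations become
\begin{equation}\label{matrix}
\ddot X=-LX,\qquad L=L(G)=\sum_{i<j}m_im_j\,(e_{ij}^TGe_{ij})^{-3/2}\,e_{ij}e_{ij}^T .
\end{equation}

We shall use three known results.

\begin{thm}[Maderna--Venturelli \cite{MV}; Polimeni--Terracini \cite{PT}]\label{MVPT}
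Let $d\geq2$, $x^0\in\X$ and $b\in\Omega$. There is a continuous $x:[0,+\infty)\to\X$ with $x(0)=x^0$ which is a collisionless solution for $t>0$, satisfies $\dot x(+\infty)=b$, and minimizes the action $\int\frac12\|\dot x\|^2+U(x)\,\ud t$ with fixed ends on every compact interval.
\end{thm}

\begin{lem}[Chazy; see {\cite[Lemma 4.1]{MV}}]\label{chazy}
Let $x:[0,+\infty)\to\Omega$ be hyperbolic with limit velocity $b$, and let $\eta>0$. There is $t_1$ such that every solution $y$ with initial state close enough to that of $x$ is hyperbolic, with $\|\dot y(+\infty)-b\|<\eta$ and $\|y(t)-bt\|<\eta t$ for $t>t_1$.
\end{lem}

\begin{thm}[Sundman; see \cite{Win,FT}]\label{sundman}
Let $x$ be a collisionless solution on $(0,t_0)$ with $x(t)\to0$ as $t\to0^+$. As $t\to0^+$, the curve $t^{-2/3}x(t)$ stays in a compact subset of $\Omega$, each of its limit points $y$ satisfies $\nabla U(y)=-\frac29y$, and $\dot x-\frac{2}{3t}x=o(t^{-1/3})$.
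\end{thm}

The following trace inequality is also known. We recall the argument of Albouy and Moeckel (see \cite{MoeCC}).

\begin{lem}\label{trace}
If $y\in\Omega$ and $\nabla U(y)=-\lambda y$, then $\tr L\geq n\lambda$ at $y$, with equality only if $y$ is a regular simplex.
\end{lem}

\begin{proof}
Put $S_{ij}=|y_{ij}|^{-3}-\lambda$. Then $\sum_{k\neq i}m_kS_{ik}y_{ik}=0$ for each $i$, and $\tr L-n\lambda=\sum_{i\neq j}m_jS_{ij}$. Multiply the $i$-th equation by $y_{ij}/|y_{ij}|^2$ and sum over all $i\neq j$. Using $2\,y_{ik}\cdot y_{ij}=|y_{ij}|^2+|y_{ik}|^2-|y_{jk}|^2$, we get
\[
N(\tr L-n\lambda)=\sum_{i<j}\ \sum_{k\neq i,j}m_k\,\frac{(S_{jk}-S_{ik})(|y_{ik}|^2-|y_{jk}|^2)}{|y_{ij}|^2}.
\]
Every term is nonnegative, and all of them vanish only if all the distances are equal.
\end{proof}

\section{Existence and uniqueness of non-flat ejection motions}

In this section we prove Theorem \ref{ejection}.

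\subsection{Behaviour at the collision}

\begin{lem}\label{span}
An ejection motion with non-flat limit velocity $b$ takes place in the $n$-dimensional subspace of $\R^d$ spanned by $b$. Regarded as an $n\times n$ matrix, it has $X^T\dot X$ symmetric.
\end{lem}

\begin{proof}
The angular momentum $X^T\dot X-\dot X^TX$ is constant, and it is $O(t^{1/3})$ by Theorem \ref{sundman}. Hence it vanishes. Choose coordinates with $b=(b_1,0)$, where $b_1$ is invertible, and write $X=(X_1,X_2)$. Then $X_1^T\dot X_1$ is symmetric and $X_1^T\dot X_2=\dot X_1^TX_2$. For large $t$ the matrix $X_1$ is invertible, and these two relations give $\frac{\ud}{\ud t}(X_1^{-1}X_2)=0$. Since $X_1^{-1}X_2\to0$, we have $X_2=0$ for large $t$, and so for all $t$ by \eqref{matrix}.
\end{proof}

If such a motion is non-flat, the matrix $Z=\dot XX^{-1}$ is therefore symmetric, and it solves
\begin{equation}\label{riccati}
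\dot Z=-Z^2-L .
\end{equation}
The next statement is closely related to the results of Montgomery and Yu \cite{MY}, who proved in particular that a non-coplanar total collision of four bodies tends to the regular tetrahedron. We include a short proof of the case we need.

\begin{lem}\label{simplex}
Let $X$ be a non-flat ejection motion with non-flat limit velocity. As $t\to0^+$, the matrix $t^{-4/3}XX^T$ tends to the Gram matrix of a regular simplex, and $tZ\to\frac23\Id$.
\end{lem}

\begin{proof}
Suppose that no limit point of $t^{-2/3}X$ is a regular simplex. By Theorem \ref{sundman} and Lemma \ref{trace} there is $\delta>0$ with $t^2\tr L\geq n(\frac29+\delta)$ for small $t$. By \eqref{riccati} and the Cauchy--Schwarz inequality, the function $p=t\tr Z/n$ then satisfies
\[
t\dot p\leq-\big(p-\tfrac13\big)\big(p-\tfrac23\big)-\delta .
\]
For some $\eta,k>0$, the right-hand side is at most $-k(1+p^2)$ whenever $p\geq\frac23-\eta$. If $p$ reached this range at a small time, it would blow up at an earlier positive time. Hence $p<\frac23-\eta$ for small $t$. Since $t\frac{\ud}{\ud t}\log|\det X|=np$, we get $|\det X|\geq k't^{n(2/3-\eta)}$ near $0$, with $k'>0$. This contradicts $X=O(t^{2/3})$.

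So some limit point is a regular simplex. A non-flat limit point has $L=\frac29\Id$, so all its distances equal $(9/2)^{1/3}$. Being non-flat is an open condition, so this Gram matrix is isolated in the limit set of $t^{-4/3}XX^T$. That set is connected, which proves the first claim. The second follows from Theorem \ref{sundman}.
\end{proof}

\subsection{Existence}

Apply Theorem \ref{MVPT} with $x^0=0$ in dimension $\max\{d,n+1\}$. By Lemma \ref{span} the minimizer $X$ lies in the span of $b$, and there is a direction orthogonal to this span. The second variation of the action in that direction gives
\[
Q_0(y):=\int_0^{+\infty}|\dot y|^2-Ly\cdot y\ \ud t\geq0\qquad\text{for all } y\in C_c^\infty((0,+\infty),\R^n).
\]
Since $L=O(t^{-2})$ near $0$, Hardy's inequality extends this to $H_0^1(0,T)$ for every $T$.

Regard $X$ as a square matrix, and suppose that $X(t_1)w=0$ with $t_1>0$ and $w\neq0$. Let $y=Xw$ on $(0,t_1)$ and $y=0$ on $(t_1,2t_1)$. Then $y\in H^1_0$, and integration by parts gives $Q_0(y)=0$. Thus $y$ minimizes $Q_0$ and solves $\ddot y=-Ly$ on $(0,2t_1)$. As it vanishes on an interval, it vanishes identically. Hence $Xw\equiv0$ and $bw=0$, a contradiction. So $X$ is non-flat, and Lemma \ref{simplex} applies to it.

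\subsection{Uniqueness}

Let $X,Y$ be non-flat ejection motions with limit velocity $b$. By Lemma \ref{span} we may regard both as $n\times n$ matrices. Put $\varphi=X-Y$ and
\[
W=\langle\varphi,\dot\varphi\rangle-\tfrac12\langle(Z_X+Z_Y)\varphi,\varphi\rangle .
\]
We have $-\ddot\varphi=\frac12(L_X+L_Y)\varphi+\frac12(L_X-L_Y)(X+Y)$. Together with \eqref{riccati}, this gives
\begin{equation}\label{monotone}
2\dot W=\|\dot\varphi-Z_X\varphi\|^2+\|\dot\varphi-Z_Y\varphi\|^2+\sum_{i<j}m_im_j\big(|y_{ij}|^{-3}-|x_{ij}|^{-3}\big)\big(|x_{ij}|^2-|y_{ij}|^2\big),
\end{equation}
and every term on the right is nonnegative.

As $t\to0^+$, Theorem \ref{sundman} and Lemma \ref{simplex} give $W=O(t^{1/3})$. As $t\to+\infty$, the accelerations are $O(t^{-2})$, so $\dot\varphi=O(1/t)$ and $\varphi=O(\log t)$, while $Z_X,Z_Y=O(1/t)$. Thus $W$ tends to $0$ at both ends, and the right-hand side of \eqref{monotone} vanishes. In particular $\dot\varphi=Z_X\varphi$, which means that $X^{-1}\varphi$ is constant. It tends to $0$ at infinity, so $X=Y$. This proves Theorem \ref{ejection}.

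\section{The reduced flow near total collision}\label{sec:flow}

\subsection{The rest points}

To a non-flat state $(X,\dot X)$, in any dimension, we associate
\[
G=XX^T,\qquad Z=\dot XX^TG^{-1},\qquad \Sigma=(\dot X-ZX)(\dot X-ZX)^T\geq0 .
\]
These matrices determine the state up to an isometry. Conversely, every triple with $G>0$ and $\Sigma\geq0$ comes from the state
\begin{equation}\label{lift}
X=(G^{1/2},0),\qquad \dot X=(ZG^{1/2},\Sigma^{1/2})
\end{equation}
in $\R^{2n}$. Equation \eqref{matrix} gives
\[
\dot G=ZG+GZ^T,\qquad \dot Z=-Z^2-L+\Sigma G^{-1},\qquad \dot\Sigma=-Z\Sigma-\Sigma Z^T .
\]
Put $r=\|X\|$, $g=r^{-2}G$, $z=r^{3/2}Z$, $\sigma=r\Sigma$ and $\ud\tau=r^{-3/2}\ud t$. With $v=\tr(zg)=r^{1/2}\dot r$ and primes denoting $\ud/\ud\tau$, we obtain
\begin{equation}\label{reduced}
g'=zg+gz^T-2vg,\qquad z'=-z^2-L(g)+\sigma g^{-1}+\tfrac32vz,\qquad \sigma'=-z\sigma-\sigma z^T+v\sigma .
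\end{equation}
We consider \eqref{reduced} on the manifold $\mathcal G$ where $g>0$, $\tr g=1$, $z$ is arbitrary and $\sigma$ is symmetric. The points with $\sigma\geq0$ are called \emph{physical}. The function
\[
E=\tfrac12\tr(zgz^T+\sigma)-U(g)
\]
satisfies $E'=vE$, and it equals $rh$ along motions. Time reversal acts by $z\mapsto-z$.

Let $g_0$ be the Gram matrix of the regular simplex of norm one, and let $v_0=\sqrt{2U(g_0)}$. Since $L(g_0)=U(g_0)\Id$, the points $P_\pm=(g_0,\pm v_0\Id,0)$ are rest points.

\begin{lem}\label{hyperbolic}
The point $P_+$ is hyperbolic. Its unstable manifold has dimension $q+1$ and lies in $\mathcal N=\{\sigma=0,\ z=z^T\}$, and $\ud E$ is nonzero on its tangent space. Its stable manifold lies in $\{E=0\}$.
\end{lem}

\begin{proof}
The submanifold $\mathcal N$ is invariant. Normally to $\mathcal N$ the linearization is triangular, with eigenvalue $-v_0$ on $\sigma$ and eigenvalue $-v_0/2$ on the antisymmetric part of $z$.

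Tangentially, write $\delta z=\nu\Id+y$ with $\tr(yg_0)=0$, and let $\Lambda=-\ud L(g_0)$. By \eqref{matrix}, $\Lambda$ is a positive definite operator on symmetric matrices, and $\tr((\Lambda\,\delta g)g_0)=\frac32U(g_0)\tr\delta g=0$. The linearization is
\[
\nu'=v_0\nu,\qquad \delta g'=yg_0+g_0y,\qquad y'=-\tfrac12v_0y+\Lambda\,\delta g .
\]
Thus $\delta g''+\frac12v_0\,\delta g'=\mathcal T\delta g$ on the $q$-dimensional space of traceless symmetric matrices. Here $\mathcal T$ is the restriction of a product of two positive definite operators, so its eigenvalues are positive. This gives $q$ positive and $q$ negative exponents, in addition to the exponent $v_0$. Finally $\ud E=v_0\nu$ on the tangent space of $\mathcal N$, and the last claim follows from $E'=vE$.
\end{proof}

Straightening the invariant manifolds, we obtain a chart $(E,u,s)$ centred at $P_+$, with $u\in\R^q$, in which $v>0$ and
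\[
W^u_{\rm loc}=\{s=0\},\qquad W^s_{\rm loc}=\{E=0,\ u=0\}.
\]
In this chart we divide the vector field by $v$, so that $E'=E$. We use the standard description of the passage near a hyperbolic rest point.

\begin{lem}[Shilnikov; see \cite{Deng}]\label{passage}
There are $\delta,K,\lambda>0$ with the following property. For all $T>0$ and $|E_1|,|u_1|,|s_0|\leq\delta$ there is an orbit segment $\gamma:[0,T]\to\mathcal G$ in the chart, depending continuously on these data, such that
\[
s(0)=s_0,\qquad (E,u)(T)=(E_1,u_1),\qquad |u(0)|+|s(T)|\leq K\exp(-\lambda T).
\]
\end{lem}

We take $\delta$ so small that the points $(E,u,0)$ with $|E|,|u|\leq\delta$ tend to $P_+$ in the past without leaving the chart.

\subsection{The limit shape on the unstable manifold}

A physical point with $E>0$ determines a motion of energy $1$, through \eqref{lift} with $r=E$. If this motion is hyperbolic, let $\Phi$ be the Gram matrix of its limit velocity. The values of $\Phi$ lie in the $q$-dimensional affine space of symmetric matrices of trace $2$.

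\begin{prop}\label{exit}
Let $b$ be non-flat with $\|b\|^2=2$, and let $E_1>0$ be small. There is $u_b$ with $|u_b|<\delta$ such that:
\begin{enumerate}
\item[(a)] the physical points of a compact neighbourhood $\mathcal V_b$ of $(E_1,u_b,0)$ generate motions that are non-flat and hyperbolic in the future, and $\Phi$ is continuous on these points;
\item[(b)] on a small closed ball $B_b$ centred at $u_b$, the map $u\mapsto\Phi(E_1,u,0)-bb^T$ vanishes only at $u_b$ and has Brouwer degree $\pm1$.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma \ref{simplex}, and since $E=r\to0$, the reduced orbit of the motion of Theorem \ref{ejection} tends to $P_+$ in the past. So it contains a point $(E_1,u_b,0)$, at which $\Phi=bb^T$. Statement (a) follows from the continuity of \eqref{lift} and from Lemma \ref{chazy}. Indeed, nearby motions are non-flat for $t>t_1$ because they are close to $bt$, and for $t\leq t_1$ by continuous dependence.

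For $u$ near $u_b$, the point $(E_1,u,0)$ is physical by Lemma \ref{hyperbolic}. In the past its orbit stays in the chart and $r$ decays exponentially in $\tau$, so total collision is reached in finite Newtonian time. It therefore generates a non-flat ejection motion, and it is the first point of that motion with $r=E_1$. If two such points have the same value of $\Phi$, their motions are congruent by Theorem \ref{ejection}, so the points coincide. Hence the map in (b) is continuous and injective, and its degree is $\pm1$.
\end{proof}

\section{The parabolic connection}

Let $d\geq n$ be even, and let $J$ be a \emph{complex structure} on $\R^d$, that is, $J\in O(d)$ and $J^2=-\Id$. Complex scalars act on $\R^d$ and on $\X$ through $J$. Let $c\in\X$ be a regular simplex with unit edges, so that $\nabla U(c)=-c$. Then
\[
x_*(t)=\rho\,e^{J\theta}c,\qquad \rho=\frac1{1+\cos\theta},\qquad \dot\theta=\rho^{-2},\qquad \theta(0)=0,\qquad -\pi<\theta<\pi,
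\]
is a solution of zero energy. Its reduced orbit has $g\equiv g_0$. From $\dot x_*=(\rho^{-1}\sin\theta+\rho^{-2}J)x_*$ we see that this orbit tends to $P_\pm$ as $\theta\to\pm\pi$.

\subsection{Jacobi fields}

From now on primes denote $\ud/\ud\theta$. The substitution $x=\rho e^{J\theta}\Xi$ turns \eqref{newton} into $\Xi''+2J\Xi'=\rho(\Xi+\nabla U(\Xi))$. So the Jacobi fields along $x_*$ are the fields $\rho e^{J\theta}\xi$ with
\begin{equation}\label{jacobi}
\xi''+2J\xi'=\rho D\xi,\qquad (D\xi)_i=3\sum_{j\neq i}m_j(\xi_{ij}\cdot c_{ij})\,c_{ij}.
\end{equation}
The operator $D$ is symmetric, with $\langle D\xi,\xi\rangle=3\sum_{i<j}m_im_j(\xi_{ij}\cdot c_{ij})^2$. Its rank is $q+1$, because the edge lengths of a simplex are independent. Since $Dc=3c$ and $DJc=0$, equation \eqref{jacobi} splits along $\X=\C c\oplus\X_0$, where $\X_0=(\C c)^\perp$. On $\X_0$ the rank of $D$ is $q$.

Put $\psi=\pi\mp\theta$. Let $\RR_\pm$ be the space of solutions such that, for some $\eta>0$,
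\[
\|\xi\|+\psi\|\xi'\|=O(\psi^{1+\eta})\qquad\text{as }\theta\to\pm\pi .
\]
Since $\rho=2\psi^{-2}+O(1)$, the endpoints are regular singular points. Their exponents are the roots of $\lambda(\lambda-1)=2\kappa$, where $\kappa$ runs through the eigenvalues of $D$. An exponent greater than $1$ arises exactly when $\kappa>0$. The standard theory of such equations \cite{CL} gives the following, for any equation of this form in which $D$ has nonnegative spectrum:
\begin{quote}
$(*)$\quad The dimension of $\RR_\pm$ is the number of nonzero eigenvalues of $D$, counted with multiplicity. Where this number is constant, $\RR_\pm$ depend analytically on any parameters on which $D$ and $J$ depend analytically.
\end{quote}
On $\C c$, both spaces are spanned by the field $\dot x_*$, which corresponds to
\[
\xi_*=(1+\cos\theta)\big(\sin\theta+(1+\cos\theta)J\big)c .
\]

\begin{defn}
The complex structure $J$ is \emph{admissible} if $\RR_+\cap\RR_-=\R\xi_*$. Equivalently, $\RR_+\cap\RR_-$ contains no nonzero solution with values in $\X_0$.
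\end{defn}

\subsection{Transversality}

Let $\mathcal S$ be the space of solutions of \eqref{jacobi} with values in $\X_0$. For small $\xi\in\mathcal S$ and small $\varepsilon$, add the initial data of $\rho e^{J\theta}\xi$ to the state $(x_*(0),\dot x_*(0))$. Then multiply the velocity by the factor close to $1$ that makes $E=\varepsilon$. Let $\Gamma(\xi,\varepsilon)\in\mathcal G$ be the reduction of the resulting state. Variations in $\X_0$ do not change the energy to first order, so the factor is $1+O(|\xi|^2+|\varepsilon|)$.

Fix a time $\tau_0$ at which the orbit of $\Gamma(0,0)$ lies in $W^s_{\rm loc}$ with $|s|<\delta$. Let $(E^+,u^+,s^+)(\xi,\varepsilon)$ be the coordinates of the orbit of $\Gamma(\xi,\varepsilon)$ at time $\tau_0$. Define $(E^-,u^-,s^-)$ in the same way, in the same chart, for the time reversed motion. Put $F_\pm(\xi)=u^\pm(\xi,0)$, so that $F_\pm(0)=0$.

\begin{prop}\label{transversal}
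If $J$ is admissible, the differential of $(F_+,F_-):\mathcal S\to\R^{2q}$ at $0$ is surjective.
\end{prop}

\begin{proof}
The expression $\omega(\xi,\zeta)=\langle\xi',\zeta\rangle-\langle\xi,\zeta'\rangle+2\langle J\xi,\zeta\rangle$ is independent of $\theta$ and defines a symplectic form on $\mathcal S$. The spaces $\RR^0_\pm=\RR_\pm\cap\mathcal S$ have dimension $q$.

Let $\ud F_+(\xi)=0$. Since $E^+(\cdot,0)\equiv0$, the corresponding solution of the linearization of \eqref{reduced} is tangent to the stable manifold, so it tends to $0$. Along $x_*$ the matrix $g$ is constant, so its variation $\delta g$ is not affected by the change of time. As $\xi\perp c$, it is given by
\[
e_{ij}^T\,\delta g\,e_{ij}=2\|c\|^{-2}\,\xi_{ij}\cdot c_{ij}.
\]
Hence $D\xi\to0$ as $\theta\to\pi$. Integrating \eqref{jacobi} once gives $\xi'+2J\xi=O(1/\psi)$, and then $\xi=O(|\log\psi|)$ and $\xi'=O(1/\psi)$. Letting $\theta\to\pi$, we find $\omega(\xi,\zeta)=0$ for every $\zeta\in\RR_+^0$.

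Thus $\ker\ud F_+$ is contained in the $\omega$-orthogonal of $\RR^0_+$, which has codimension $q$. Since $F_+$ takes values in $\R^q$, the two spaces coincide and $\ud F_+$ is surjective. The same holds for $F_-$. The $\omega$-orthogonal of $\ker\ud F_++\ker\ud F_-$ is therefore $\RR^0_+\cap\RR^0_-=\{0\}$. So the two kernels span $\mathcal S$, which proves the claim.
\end{proof}

\section{Existence of admissible complex structures}\label{sec:adm}

\subsection{A criterion}

Consider the equation $\xi''+2J\xi'=\rho D\xi$ on any Euclidean space with a complex structure $J$, where $D$ is symmetric and nonnegative. Put
\[
H=\tfrac13(D-JDJ),\qquad C=\tfrac13(D+JDJ),\qquad \Delta(w)=3\|w\|^2-5\langle Hw,w\rangle+2\|Cw\|^2 .
\]
Then $D=\frac32(H+C)$. Both $H$ and $C$ are symmetric, $H$ commutes with $J$, and $C$ anticommutes with $J$.

\begin{lem}\label{criterion}
If $H\leq\Id$ and $\Delta(w)>0$ for all $w\neq0$, then $\RR_+\cap\RR_-=\{0\}$.
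\end{lem}

\begin{proof}
For $\xi\in H^1_0(-\pi,\pi)$ with Fourier series $\sum_k e^{kJ\theta}\hat\xi_k$, let
\begin{equation}\label{Q}
Q(\xi)=\frac1{2\pi}\int_{-\pi}^{\pi}\langle\xi',\xi'+2J\xi\rangle+\rho\langle D\xi,\xi\rangle\,\ud\theta
=\sum_kk(k+2)\|\hat\xi_k\|^2+\frac1{2\pi}\int_{-\pi}^{\pi}\rho\langle D\xi,\xi\rangle\,\ud\theta .
\end{equation}
This form is continuous by Hardy's inequality, and every solution in $H^1_0$ lies in its kernel. Only the mode $k=-1$ contributes negatively. For a vector $w$, consider the test function
\begin{align*}
\xi^w&=\tfrac23\cos\tfrac\theta2\,\Big[\big(2e^{-J\theta/2}+e^{-3J\theta/2}\big)w-e^{J\theta/2}Cw\Big]\\
&=e^{-J\theta}w+\tfrac13(2w-Cw)+\tfrac13e^{-2J\theta}w-\tfrac13e^{J\theta}Cw .
\end{align*}
By the second expression, the series in \eqref{Q} equals $-\|w\|^2+\frac13\|Cw\|^2$. By the first expression and $\rho\cos^2\frac\theta2=\frac12$, the last term of \eqref{Q} equals
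\[
\tfrac13\big(5\langle Hw,w\rangle+\langle HCw,Cw\rangle-4\|Cw\|^2\big).
\]
Since $H\leq\Id$, we conclude that $Q(\xi^w)\leq-\frac13\Delta(w)$.

Let $\xi\in\RR_+\cap\RR_-$ and $w=\hat\xi_{-1}$. The function $\xi-\xi^w$ has no mode $-1$, and $\xi$ lies in the kernel of $Q$. Therefore
\[
0\leq Q(\xi-\xi^w)=Q(\xi^w)\leq-\tfrac13\Delta(w),
\]
so $w=0$. Now $Q(\xi)=0$ forces $\xi=\hat\xi_0+e^{-2J\theta}\hat\xi_{-2}$. As $\xi(\pi)=\xi'(\pi)=0$, we get $\xi=0$.
\end{proof}

\subsection{Arbitrary masses}

Let $\omega_{ijk}=Jc_{ij}\cdot c_{ik}$. This number is invariant under cyclic permutations of the indices, and it does not depend on the masses.

\begin{prop}\label{triangles}
If $|\omega_{ijk}|<\sqrt3/10$ for all distinct $i,j,k$, then $J$ is admissible for all masses.
\end{prop}

\begin{proof}
For $w\in\X$, let $\alpha_{ij}=\alpha_{ji}\in\C$ have real part $w_{ij}\cdot c_{ij}$ and imaginary part $w_{ij}\cdot Jc_{ij}$. Then
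\[
(Hw)_i=\sum_{j\neq i}m_j\alpha_{ij}c_{ij},\qquad (Cw)_i=\sum_{j\neq i}m_j\bar\alpha_{ij}c_{ij},\qquad \langle Hw,w\rangle=\sum_{i<j}m_im_j|\alpha_{ij}|^2\leq\|w\|^2 .
\]
For each triple $i<j<k$, put
\begin{align*}
\pi_{ijk}&=\alpha_{ij}\bar\alpha_{ik}+\alpha_{ik}\bar\alpha_{jk}+\alpha_{jk}\bar\alpha_{ij},\\
s_{ijk}&=|\alpha_{ij}-\alpha_{ik}|^2+|\alpha_{ik}-\alpha_{jk}|^2+|\alpha_{jk}-\alpha_{ij}|^2 .
\end{align*}
Using $c_{ij}\cdot c_{ik}=\frac12$, we find $\|Hw\|^2=A+B$ and $\|Cw\|^2=A-B$, where
\begin{align*}
A&=\sum_{i<j}m_im_j(m_i+m_j)|\alpha_{ij}|^2+\sum_{i<j<k}m_im_jm_k\operatorname{Re}\pi_{ijk},\\
B&=2\sum_{i<j<k}m_im_jm_k\,\omega_{ijk}\operatorname{Im}\pi_{ijk}.
\end{align*}
Multiplying $\langle Hw,w\rangle$ by $\sum m_k=1$ gives
\[
\langle Hw,w\rangle-A=\tfrac12\sum_{i<j<k}m_im_jm_k\,s_{ijk}.
\]
The number $|\operatorname{Im}\pi_{ijk}|$ is twice the area of the triangle with vertices $\alpha_{ij},\alpha_{ik},\alpha_{jk}$ in $\C$. By Weitzenb\"ock's inequality it is at most $s_{ijk}/(2\sqrt3)$. Therefore
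\begin{align*}
\Delta(w)&=3\|w-Hw\|^2+\langle Hw,w\rangle-A-5B\\
&\geq3\|w-Hw\|^2+\sum_{i<j<k}m_im_jm_k\Big(\frac12-\frac{5|\omega_{ijk}|}{\sqrt3}\Big)s_{ijk}\ \geq\ 0 .
\end{align*}
If $\Delta(w)=0$, all the $\alpha_{ij}$ equal one number $\alpha$, and $w=Hw=\alpha c$. So Lemma \ref{criterion} applies on $\X_0$.
\end{proof}

\begin{cor}\label{allmasses}
There is a complex structure which is admissible for all masses if $d=2N-2$, and also if $d\geq\max\{N,134\}$ is even.
\end{cor}

\begin{proof}
If $d=2n$, choose $J$ mapping the span of $c$ onto its orthogonal complement. Then $\omega_{ijk}=0$.

In the second case let $l=d/2$, and let $O$ be the orthogonal $l\times l$ matrix with entries
\[
O_{jk}=l^{-1/2}\big(\cos(2\pi jk/l)+\sin(2\pi jk/l)\big),\qquad |O_{jk}|\leq2/\sqrt d .
\]
Take $J=\left(\begin{smallmatrix}0&-O^T\\O&0\end{smallmatrix}\right)$. Let $c$ be a translate of $(f_1,\dots,f_N)/\sqrt2$, where $(f_i)$ is the standard basis of $\R^d$. Then $2\omega_{ijk}=Jf_i\cdot f_j+Jf_j\cdot f_k+Jf_k\cdot f_i$. Two of the three indices lie in the same block, so one term vanishes. Hence $|\omega_{ijk}|\leq2/\sqrt d<\sqrt3/10$.
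\end{proof}

\begin{prop}\label{planar}
If $N=3$ and $d=2$, then $J$ is admissible for all masses.
\end{prop}

\begin{proof}
Identify $\R^2$ with $\C$. Let $Q_K$ be the form \eqref{Q} on $\C$ with $D\zeta=3\operatorname{Re}\zeta$. In this case the test functions $\xi^w$ are the real linear combinations of
\[
\zeta_1=(1+\cos\theta)\big(\sin\theta+i(1+\cos\theta)\big),\qquad \zeta_2=\cos\theta(1+\cos\theta)-i\sin\theta(2+\cos\theta).
\]
Direct substitution shows that both solve $\zeta''+2i\zeta'=3\rho\operatorname{Re}\zeta$. So, with $w=\hat\zeta_{-1}$, every $\zeta\in H^1_0$ satisfies $Q_K(\zeta)=Q_K(\zeta-\xi^w)\geq0$. Equality requires $\zeta-\xi^w$ to be a multiple of $1-e^{-2i\theta}$ with zero real part, that is, $\zeta=\xi^w$.

For $\xi\in\RR_+\cap\RR_-$ we have $0=Q(\xi)=\sum_{i<j}m_im_jQ_K(\xi_{ij}/c_{ij})$. Hence each $\xi_{ij}/c_{ij}$ is a real combination of $\zeta_1$ and $\zeta_2$. Since $\xi'(\pi)=0=\zeta_1'(\pi)$ and $\zeta_2'(\pi)\neq0$, we get $\xi_{ij}=\lambda_{ij}\zeta_1c_{ij}$ with $\lambda_{ij}$ real. The relation $\xi_{12}+\xi_{23}+\xi_{31}=0$ makes the three $\lambda_{ij}$ equal, so $\xi\in\R\xi_*$.
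\end{proof}

\subsection{Almost all masses in the smallest even dimension}

\begin{prop}\label{generic}
Let $d\geq4$ be even and $N\leq d+1$. There is a complex structure which is admissible for all masses outside a closed set of measure zero.
\end{prop}

\begin{proof}
Fix a connected component $\mathcal J$ of the analytic manifold of complex structures. Fix also a regular simplex with $d+1$ vertices and unit edges, and let $c$ consist of its first $N$ vertices, up to translation. Let $\mathcal P_N$ be the open simplex of masses with sum $1$.

In the relative coordinates $\xi_i-\xi_1$, the operator $D$ depends linearly on the masses. The intersection $\RR_+\cap\RR_-$ always contains $\xi_*$. By $(*)$, the pairs $(m,J)$ for which it is larger form a closed analytic subset $\mathcal Z_N$ of the connected manifold $\mathcal P_N\times\mathcal J$. We prove by induction on $N$ that $\mathcal Z_N$ is proper, and hence nowhere dense. For $N=2$ it is empty, since $D$ has rank one.

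Let $N\geq3$, and first put $m_N=0$, with $(m_1,\dots,m_{N-1})\in\mathcal P_{N-1}$. Equation \eqref{jacobi} is then triangular. The first $N-1$ bodies obey their own equation. If their relative displacements vanish, $\zeta=\xi_N-\xi_1\in\R^d$ solves
\begin{equation}\label{massless}
\zeta''+2J\zeta'=\rho D_*\zeta,\qquad D_*\zeta=3\sum_{j<N}m_j(\zeta\cdot c_{Nj})\,c_{Nj}.
\end{equation}
The operator $D_*$ has rank $N-1$. So $D$ still has $N(N-1)/2$ nonzero eigenvalues, and by $(*)$ the spaces $\RR_\pm$ are continuous up to $m_N=0$.

We claim that $\RR_+\cap\RR_-=\{0\}$ for \eqref{massless} on an open dense subset of $\mathcal P_{N-1}\times\mathcal J$. By $(*)$ it suffices to give one example. When $m_1=m_2=\frac12$ and the other masses vanish, the nonzero eigenvalues of $D_*$ are $\frac94$ and $\frac34$. Since $d\geq4$, we can choose $J\in\mathcal J$ mapping the range of $D_*$ into its orthogonal complement. Then $\R^d$ is an orthogonal sum of complex lines on which $D_*=\operatorname{diag}(\kappa,0)$, with $\kappa\in\{\frac94,\frac34,0\}$. On each of them
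\[
H=\tfrac\kappa3\Id<\Id,\qquad \Delta(w)=\tfrac19(3-\kappa)(9-2\kappa)|w|^2 .
\]
The hypotheses of Lemma \ref{criterion} hold strictly, so they persist for nearby masses in $\mathcal P_{N-1}$. This proves the claim.

Choose a point of this open dense set outside $\mathcal Z_{N-1}$, and let $\xi\in\RR_+\cap\RR_-$ for $m_N=0$. After subtracting a multiple of $\xi_*$, the first $N-1$ bodies have zero relative displacements. Then $\zeta=0$ by the claim. So $\RR_+\cap\RR_-=\R\xi_*$ at $m_N=0$, and by continuity the same is true for small $m_N>0$. This completes the induction.

Finally, take $(m^0,J)\notin\mathcal Z_N$. The masses $m$ with $(m,J)\in\mathcal Z_N$ form a proper analytic subset of $\mathcal P_N$, which is closed and has measure zero.
\end{proof}

\section{Existence of bi-hyperbolic motions}

We now prove Theorem \ref{main}. By Corollary \ref{allmasses} and Propositions \ref{planar} and \ref{generic}, in each case of the theorem there is an even $d_0$, with $n\leq d_0\leq d$, for which $\R^{d_0}$ carries an admissible complex structure. It is enough to find a motion in $\R^{d_0}$ whose limit velocities have Gram matrices $aa^T$ and $bb^T$. An isometry of $\R^d$ then makes the incoming velocity equal to $a$, and the outgoing one is of the form $Rb$.

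Apply Proposition \ref{exit} to $a$ and to $b$, with the same $E_1$. The physical points form closed subsets of $\mathcal V_a$ and $\mathcal V_b$. By Tietze's theorem we extend $\Phi$ from them to continuous maps $\Phi_a$ on $\mathcal V_a$ and $\Phi_b$ on $\mathcal V_b$, with values in the same affine space. By Proposition \ref{transversal} there is a small closed ball $B$, centred at $0$ in a $2q$-dimensional subspace of $\mathcal S$, on which $(F_+,F_-)$ is a diffeomorphism onto a neighbourhood of $0$. We take $B$ so small that $|s^\pm(\xi,\varepsilon)|<\delta$ for $\xi\in B$ and small $\varepsilon$.

Let $\varepsilon>0$ be small and $(\xi,w^+,w^-)\in B\times B_b\times B_a$. Because $E'=vE$, the numbers $E^\pm(\xi,\varepsilon)$ are positive and tend to $0$ with $\varepsilon$, uniformly in $\xi$. Put
\[
T^\pm=\log\big(E_1/E^\pm(\xi,\varepsilon)\big).
\]
Let $\gamma^\pm$ be the segment of Lemma \ref{passage} with duration $T^\pm$, initial value $s_0=s^\pm(\xi,\varepsilon)$ and final value $(E_1,w^\pm)$. Its initial $E$-coordinate is $E^\pm(\xi,\varepsilon)$. For small $\varepsilon$ its endpoint lies in $\mathcal V_b$ for the sign $+$, and in $\mathcal V_a$ for the sign $-$. Define a continuous map with values in $\R^{4q}$ by
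\[
\Psi_\varepsilon(\xi,w^+,w^-)=
\begin{pmatrix}
u^+(\xi,\varepsilon)-u(\gamma^+(0))\\[2pt]
u^-(\xi,\varepsilon)-u(\gamma^-(0))\\[2pt]
\Phi_b(\gamma^+(T^+))-bb^T\\[2pt]
\Phi_a(\gamma^-(T^-))-aa^T
\end{pmatrix}.
\]
As $\varepsilon\to0$ we have $T^\pm\to+\infty$ uniformly. By Lemma \ref{passage}, $\Psi_\varepsilon$ converges uniformly to the product map
\[
\Psi_0(\xi,w^+,w^-)=\big(F_+(\xi),\ F_-(\xi),\ \Phi(E_1,w^+,0)-bb^T,\ \Phi(E_1,w^-,0)-aa^T\big).
\]
By Propositions \ref{exit} and \ref{transversal}, $\Psi_0$ has no zero on the boundary of $B\times B_b\times B_a$ and has degree $\pm1$. Hence $\Psi_\varepsilon$ has a zero for every small $\varepsilon>0$.

At such a zero, let $x$ be the motion in $\R^{d_0}$ whose initial state defines $\Gamma(\xi,\varepsilon)$. Its energy is positive. We rescale it to energy $1$, so that $\|x(0)\|=\varepsilon$. The first component of $\Psi_\varepsilon$ vanishes, so the reduced orbit of $x$ passes through $\gamma^+(0)$ and then follows $\gamma^+$. It stays in $\mathcal G$, so $x$ remains non-flat, and in particular collisionless.

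The endpoint $\gamma^+(T^+)$ lies on the reduced orbit of an actual motion. It is therefore physical, and $\Phi_b=\Phi$ there. By Proposition \ref{exit}(a), $x$ is non-flat for all later times and hyperbolic. The third component of $\Psi_\varepsilon$ says that $\dot x(+\infty)$ has Gram matrix $bb^T$. The same argument for $x(-t)$, with the second and fourth components, shows that $x$ is non-flat in the past and that $\dot x(-\infty)$ has Gram matrix $aa^T$. This proves Theorem \ref{main}. \qed

\end{document}
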